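\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\dd}{\mathfrak d}
\newcommand{\Nm}{\mathrm N}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Lang--Trotter conjecture for CM curves and almost all small traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

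\begin{document}

\begin{abstract}
Let $E/\Q$ be a fixed elliptic curve with complex multiplication. We prove the Lang--Trotter asymptotic formula for the primes $p\le X$ with $a_p(E)=r$, for almost all $|r|\le X^{1/6+\eps}$. We also prove the Hardy--Littlewood asymptotic formula for the primes $n^2+b^2\le X$, for almost all $b\le X^{1/6+\eps}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ and write $a_p(E)=p+1-\#E(\mathbb F_p)$. A well-known conjecture of Lang and Trotter \cite{LT} predicts that for every integer $r\neq0$
\begin{equation}\label{eq:LT}
\sum_{\substack{p\le X\\ a_p(E)=r}}\log p=(C_{E,r}+o(1))X^{1/2}
\end{equation}
with an explicit constant $C_{E,r}\ge0$. This holds on average over large families of curves \cite{DP}, but there is no pair $E$, $r\ne0$ for which the sum is known to be unbounded. If $E$ has complex multiplication, then \eqref{eq:LT} is a statement about prime values of quadratic polynomials (see \cite{WX}, and \eqref{eq:CEr} below for the constant). For example, the curve $y^2=x^3-x$ leads to the polynomials $n^2+b^2$, and $r=2$ leads to Landau's problem on $n^2+1$.

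We keep the curve fixed and ask how small $R$ can be if \eqref{eq:LT} is to hold for almost all $|r|\le R$. For the polynomials $n^2+b^2$, the work of Fouvry and Iwaniec \cite{FoI} allows $R=X^{1/2}(\log X)^{-C}$; see \cite{LSX} for other quadratic forms. Merikoski \cite{Me} treats sets of $X^{2/5+\eps}$ values of $b$, and indicates that his method applies also when these values are small.

Even the sum of \eqref{eq:LT} over all $|r|\le R$ is difficult, since it counts primes of an imaginary quadratic field in a sector of width $RX^{-1/2}$. For Gaussian primes, Ricci \cite{Ri} proved an asymptotic formula for this sum when $R\ge X^{1/5+\eps}$. (The range $R\geq X^{13/74+\eps}$ is attributed to Maknys in \cite{KOPSZ}.) Harman and Lewis \cite{HL} proved a lower bound when $R\ge X^{0.119}$. Our main theorem handles almost every individual trace, in a range shorter than those of all these asymptotic formulas.

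\begin{theorem}\label{thm:LT}
Let $E/\Q$ have complex multiplication, let $\eps,A>0$, and let $X^{1/6+\eps}\le R\le X^{1/2-\eps}$. Then
\[
\sum_{\substack{p\le X\\ a_p(E)=r}}\log p=C_{E,r}X^{1/2}+O\bigg(\frac{X^{1/2}}{(\log X)^A}\bigg)
\]
for all but $O(R/(\log X)^A)$ integers $0<|r|\le R$. The implied constants depend on $E,\eps,A$.
\end{theorem}

The same proof gives the following form of the Hardy--Littlewood conjecture. Let $\rho_b(p)$ be the number of roots of $n^2+b^2$ modulo $p$, and put $C_b=\prod_p\frac{1-\rho_b(p)/p}{1-1/p}$.

\begin{theorem}\label{thm:HL}
Let $\eps,A>0$ and $X^{1/6+\eps}\le R\le X^{1/2-\eps}$. Then
\[
\sum_{\substack{n\ge1\\ n^2+b^2\le X}}\Lambda(n^2+b^2)=C_bX^{1/2}+O\bigg(\frac{X^{1/2}}{(\log X)^A}\bigg)
\]
for all but $O(R/(\log X)^A)$ positive integers $b\le R$.
\end{theorem}

The exceptional set is small enough that we may sum over primes $b$. Thus the Fouvry--Iwaniec theorem on primes $p=n^2+b^2$ with $b$ prime remains true, with an asymptotic formula, under the restriction $b\le X^{1/6+\eps}$.

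Both theorems are unconditional. The constants are ineffective because of Siegel's theorem, and we obtain nothing for any prescribed value of $r$. At the exponent $1/6$ the underlying sequence has $X^{2/3}$ elements. This is the usual limit for asymptotic formulas obtained from Type I and Type II sums; see the discussion in \cite[Section 1]{Li}. To go lower we would have to count products of three factors of norm close to $X^{1/3}$, which none of our estimates can do.

\subsection{Sketch of the proof}
Let $\OO$ be the ring of integers of the CM field. By Deuring's theorem we have to count prime elements $z\in\OO$ on the lines $\Tr z=r$. Let $\gamma_r$ be the normalized error term on the $r$th line. We bound $\sum_r\gamma_r^2$ by regarding one copy of $\gamma_r$ as a weight. This requires three kinds of information.
\begin{itemize}
\item Major arcs: $\gamma_r$ has a small sum over any progression with a small modulus.
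\item Type I sums $\sum_{|d|^2\le X^{1/3}}\alpha_d\sum_n\gamma_{\Tr(dn)}$.
\item Type II sums $\sum_{z}\sum_{w}\alpha_z\beta_w\gamma_{\Tr(zw)}$, where $X^{1/3}\ll|w|^2\ll X^{2/3}$.
\end{itemize}
Precise statements are in Section \ref{sec:setup}. The Type I sums are elementary (Section \ref{sec:typeI}).

In the Type II sums (Section \ref{sec:typeII}) we apply Cauchy--Schwarz as in \cite{FI}. This leads to congruences $r_2\equiv\vartheta r_1\pmod\Delta$, where $\Delta=\det(w_1,w_2)$ may be as large as $R$. The pairs $w_1,w_2$ are nearly parallel, but they are still spread evenly over the possible $(\Delta,\vartheta)$. A second application of Cauchy--Schwarz therefore reduces matters to a mean square over $\Delta$ and $\vartheta$. We bound this by a variant of the Barban--Davenport--Halberstam type theorem of Heath-Brown and Li \cite[Corollary 2]{HBL}.

For the major arcs (Section \ref{sec:major}) we need primes in sectors of width $X^{-1/3+\eps}$. After Heath-Brown's identity, the critical case is that of four smooth factors of norm about $X^{1/4}$. The sharp fourth moment of Hecke $L$-functions in the angular aspect is not available (see \cite{JT}). In Section \ref{sec:large} we prove instead a large values estimate of the strength $\sum_{k\le K}|L(\tfrac12,\xi_k)|^6\ll K^{2+\eps}$, where $\xi_k(z)=(z/|z|)^k$. It is the angular counterpart of Jutila's sixth moment bound \cite{Ju}, and as in \cite{HB78} we start from a sum of short second moments. The off-diagonal terms are values of a Poincar\'e series at the shapes of the sublattices of $\OO$, and these shapes are well spaced. Separating the points from the Poincar\'e series by Cauchy--Schwarz is in the spirit of Grimmelt and Merikoski \cite{GM}, although here no spectral theory is needed.

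\section{Set-up and arithmetic information}\label{sec:setup}

\subsection{Notations and parameters}
Let $F\subset\mathbb C$ be an imaginary quadratic field of class number one, with ring of integers $\OO$. For $z\in\OO\setminus\{0\}$, the symbols $\Lambda(z)$, $\mu(z)$, $\tau(z)$ denote the von Mangoldt, M\"obius and divisor functions of the ideal $(z)$. We call $z$ primitive if no rational integer $g>1$ divides it. We write $n\sim N$ for $N<n\le2N$, and $e(x)=e^{2\pi ix}$.

We fix a surjective linear map $\ell:\OO\to\Z$, so that $\ell(z)=\Tr(\delta z)$ for some $\delta\in F^\times$. We fix a positive integer $q_0$, divisible by the discriminant of $F$ and by all primes at which $\delta$ is not a unit. Finally, we fix a non-empty set $\GG\subseteq(\OO/q_0)^\times$, and write $z\in\GG$ if the class of $z$ belongs to $\GG$.

Let $\eta>0$ be small and fixed, let $X$ be large, and suppose that
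\begin{equation}\label{eq:range}
\LL=\log X,\qquad X^{1/6+2\eta}\le R\le X^{1/2-\eta}.
\end{equation}
A \emph{test function} is a smooth function $f:\R\to[0,1]$, supported in $[1/2,1]$, such that $f^{(j)}\ll_j\LL^{Cj}$ for some fixed $C$. Implied constants may depend on all the fixed data.

\subsection{The sequence and its model}
For $q_0\mid q$ let $\GG_q$ be the preimage of $\GG$ in $(\OO/q)^\times$, and let
\[
\Sg_q(r)=\frac{q\,\#\{z\in\GG_q:\ \ell(z)\equiv r \bmod q\}}{|\GG_q|},\qquad \Sg(r)=\lim_{n\to\infty}\Sg_{n!}(r)\quad(r\ne0).
\]
The limit is computed in Lemma \ref{lem:sing}. For a test function $f$ and $r\ne0$ we define
\[
a(r)=\sum_{\substack{z\in\GG\\ \ell(z)=r}}\Lambda(z)f\bigg(\frac{|z|^2}X\bigg),\qquad b(r)=\mathfrak c\,\Sg(r)X^{1/2}\int_0^\infty f(u^2)\rd u,
\]
where
\[
\mathfrak c=\frac{|\OO^\times|\,|\GG|}{\pi|\delta|\,|(\OO/q_0)^\times|}.
\]
Both $a(r)$ and $b(r)$ are $O(X^{1/2}\LL)$ for $0<|r|\le R$.

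\begin{definition}[Uniform weights]
Let $\gamma_r$ be supported on $0<|r|\le R$, with $|\gamma_r|\le1$. We say that $\gamma$ is \emph{$Q$-uniform} if
\[
\bigg|\sum_{\substack{r\in I\\ r\equiv v\bmod q}}\gamma_r\bigg|\le\frac RQ
\]
for all intervals $I$, all $q\le Q$ and all $v\in\Z$.
\end{definition}

\subsection{Arithmetic information}
In each of the following propositions $A>0$ is arbitrary and $f$ is a test function. In the first two, $B$ is sufficiently large in terms of $A$ and the fixed data.

\begin{proposition}[Type I information]\label{prop:I}
If $\gamma$ is $\LL^B$-uniform and $j\in\{0,1\}$, then
\[
\sum_{\Nm\dd\le X^{1/3}}\bigg|\sum_{\substack{z\in\dd\\ z\in\GG}}\gamma_{\ell(z)}f\bigg(\frac{|z|^2}X\bigg)\log^j\frac{|z|^2}{\Nm\dd}\bigg|\ll RX^{1/2}\LL^{-A},
\]
where $\dd$ runs over the non-zero ideals of $\OO$.
\end{proposition}

\begin{proposition}[Type II information]\label{prop:II}
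Let $MN\asymp X$ and $X^{1/3}\ll N\le M$. Let $|\alpha_z|\le\tau(z)$ and $|\beta_w|\le\tau(w)$. If $\gamma$ is $\LL^B$-uniform, then
\[
\sum_{|z|^2\sim M}\ \sum_{|w|^2\sim N}\alpha_z\beta_w\gamma_{\ell(zw)}\ll RX^{1/2}\LL^{-A}.
\]
\end{proposition}

\begin{proposition}[Major arc information]\label{prop:major}
For all intervals $I\subseteq[-R,R]$, all $q\le\LL^A$ and all $v\in\Z$ we have
\[
\sum_{\substack{r\in I\setminus\{0\}\\ r\equiv v\bmod q}}(a(r)-b(r))\ll RX^{1/2}\LL^{-A}.
\]
\end{proposition}

\section{Preliminaries}

\subsection{Large sieve inequalities}
We use two forms of the large sieve \cite[Theorem 7.7]{IK}.

\begin{lemma}\label{lem:LS}
For $Q,H,Y\ge1$ and complex numbers $c_n$ we have
\begin{equation}\label{eq:LS}
\sum_{Q<q\le H}\frac1q\sum_{\substack{v\bmod q\\ (v,q)=1}}\bigg|\sum_{|n|\le Y}c_ne\Big(\frac{vn}q\Big)\bigg|^2\ll\Big(H+\frac YQ\Big)\sum_n|c_n|^2.
\end{equation}
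If $K\geq 1$, $1\le N\le X^{O(1)}$ and $c_z\ll\tau(z)^{O(1)}$, then
\begin{equation}\label{eq:MVT}
\sum_{|k|\le K}\bigg|\sum_{0<|z|^2\le N}c_z\xi_k(z)\bigg|^2\ll(K+N)N\LL^{O(1)}.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:LS} split $q$ dyadically. For \eqref{eq:MVT} group the terms along rays. The arguments of the primitive $z$ with $|z|^2\le N$ are $\gg1/N$ apart, and the ray through such a $z$ carries a total coefficient $\ll\tau(z)^{O(1)}N^{1/2}|z|^{-1}\LL^{O(1)}$. Now apply the dual large sieve.
\end{proof}

\subsection{Hecke characters}
Let $\chi$ be a character of $(\OO/q)^\times$. If $\chi\xi_k$ is trivial on $\OO^\times$, then it is a Hecke character, and its $L$-function is entire for $k\neq 0$. Otherwise the sums in (ii) and (iii) below vanish.

\begin{lemma}\label{lem:hecke}
Let $A,\eps>0$ be fixed and $q\le\LL^A$.
\begin{enumerate}
\item[(i)] For $v\in(\OO/q)^\times$ and a test function $f$,
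\[
\sum_{z\equiv v\bmod q}\Lambda(z)f\bigg(\frac{|z|^2}X\bigg)=\frac{|\OO^\times|X}{|(\OO/q)^\times|}\int_0^\infty f(u)\rd u+O(X\LL^{-A}).
\]
\item[(ii)] Let $c=1$ or $c=\mu$. For $X^\eps\ll N\ll X$, $0<|k|\le X$ and $|t|\le X$,
\[
\sum_{0<|z|^2\le N}c(z)\chi(z)\xi_k(z)|z|^{2it}\ll N\exp(-\LL^{1/4}).
\]
\item[(iii)] Let $\psi$ be supported in $[1/2,2]$, with $\psi^{(j)}\ll_jX^{j\eps}$. For $N\geq 1$ and $0<|k|\le X$,
\[
\sum_z\chi(z)\xi_k(z)\psi(|z|^2/N)\ll|k|X^{O(\eps)}.
\]
\end{enumerate}
\end{lemma}

These facts are standard. Part (i) is the Siegel--Walfisz theorem for $F$ \cite{Mi}. Part (ii) follows by Perron's formula from Coleman's Vinogradov--Korobov estimates \cite[Theorems 1 and 2]{Co}. For $k\neq0$ these give the zero-free region
\[
\Re s\ge1-\frac{c_F}{\max\{\log 2q,\ (\log U)^{2/3}(\log\log U)^{1/3}\}},\qquad U=|k|+|\Im s|+3.
\]
Part (iii) follows by Mellin inversion and the convexity bound on the line $\Re s=0$.

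\subsection{Lattice points}
For a non-zero ideal $\dd$ define $m_\dd\ge1$ by $\ell(\dd)=m_\dd\Z$. Then $\dd\cap\ker\ell$ has index $\Nm\dd/m_\dd$ in $\ker\ell$. Hence $\dd$ meets the line $\ell(z)=r$ only if $m_\dd\mid r$, and then it does so in a progression with step $\asymp\Nm\dd/m_\dd$. The pairing $\ell(zw)$ is perfect at every prime not dividing $q_0$. So if $(\dd,q_0)=1$, then $m_\dd$ is the largest rational integer dividing $\dd$.

\begin{lemma}\label{lem:div}
For fixed $C$ we have
\[
\sum_{\substack{|z|^2\ll X\\ 0<|\ell(z)|\le R}}\tau(z)^C\ll RX^{1/2}\LL^{O(1)}.
\]
\end{lemma}

\begin{proof}
We argue as in \cite[Section 3]{HBL}. Among the divisors $\dd$ of $z$ with $\Nm\dd\le|z|$, choose one with $\tau(\dd)$ maximal. If $\mathfrak p$ is a prime dividing $(z)/\dd$, then $\Nm(\mathfrak p\dd)>|z|$, and so $\tau((z)/\mathfrak p\dd)\le\tau(\dd)$. Thus $\tau(z)\le2\tau(\dd)^2$. By the remarks above, each $\dd$ with $\Nm\dd\ll X^{1/2}$ divides $\ll RX^{1/2}/\Nm\dd$ of the elements $z$ in the sum. The claim follows on summing over $\dd$.
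\end{proof}

Let $\det$ denote the determinant with respect to a fixed $\Z$-basis of $\OO$. If $w_1$ is primitive and $\Delta=\det(w_1,w_2)\ne0$, then there is a unique $\vartheta\bmod\Delta$ such that $w_2\equiv\vartheta w_1\pmod\Delta$.

\begin{lemma}\label{lem:pairs}
Given $\Delta\ne0$ and $\vartheta\bmod\Delta$, there are $O(N/|\Delta|)$ such pairs with $|w_1|^2,|w_2|^2\ll N$.
\end{lemma}

\begin{proof}
In coordinates, the matrix with columns $w_1,w_2$ equals $gD$, where $g\in\SL_2(\Z)$ and $D=\left(\begin{smallmatrix}1&\vartheta\\0&\Delta\end{smallmatrix}\right)$. By symmetry we may take $\Delta>0$. The sum of the squares of the entries of $gD$ is $2\Delta\cosh d(g^{-1}i,Di)$, where $d$ is the distance in the hyperbolic plane $\HH$. Hence $g^{-1}i$ lies in a fixed disc of area $O(N/\Delta)$. If there is any pair at all, then $N\gg\Delta$. The bound follows because the orbit $\SL_2(\Z)i$ is uniformly discrete.
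\end{proof}

\subsection{The singular series}
\begin{lemma}\label{lem:sing}
The limit $\Sg(r)$ exists, and $\Sg(r)\ll\LL$ for $0<|r|\le R$. If $q_0\mid q$, $q\le\LL^{O(1)}$ and $I\subseteq[-R,R]$ is an interval, then for every $A$
\begin{equation}\label{eq:singmean}
\sum_{\substack{r\in I\setminus\{0\}\\ r\equiv v\bmod q}}\Sg(r)=\frac{|I|}q\Sg_q(v)+O(R\LL^{-A}).
\end{equation}
If $\gamma$ is $\LL^B$-uniform with $B$ large in terms of $A$, then $\sum_r\gamma_r\Sg(r)\ll R\LL^{-A}$.
\end{lemma}

\begin{proof}
Since $\ell$ is surjective, $\Sg_{pq}=\Sg_q$ whenever $p\mid q$. For $p\nmid q_0$ we count the units of given trace in $\mathbb F_p\times\mathbb F_p$ or in $\mathbb F_{p^2}$. This gives
\[
\Sg_q(r)=\Sg_{q_0}(r)\prod_{p\mid q,\ p\nmid q_0}(1+g(p)c_p(r)).
\]
Here $c_d(r)$ is the Ramanujan sum, $g(p)=1/(p-1)^2$ for split $p$, and $g(p)=-1/(p^2-1)$ for inert $p$. The first two claims follow. Extending $g$ multiplicatively, we get
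\[
\Sg(r)=\Sg_{q_0}(r)\sum_{\substack{d\ \text{square-free}\\ (d,q_0)=1}}g(d)c_d(r).
\]
We have $\sum_{0<|r|\le R}|c_d(r)|\le\sum_{0<|r|\le R}(d,r)\ll Rd^{1/4}$. So the terms $d>\LL^{2A}$ contribute $O(R\LL^{-A})$ to either of the two sums over $r$. Each remaining term is periodic modulo $q_0d$, which proves the last claim. The mean of $c_d$ over the class $v\bmod q$ is $c_d(v)$ if $d\mid q$ and zero otherwise, which proves \eqref{eq:singmean}.
\end{proof}

\section{Proof of Proposition \ref{prop:I}}\label{sec:typeI}

Only ideals coprime to $q_0$ contribute. For such $\dd$, the set $\{z\in\dd:z\in\GG\}$ is a union of $O(1)$ cosets of $q_0\dd$. One coset meets the line $\ell(z)=r$ exactly when $r$ lies in a certain class $v\bmod q_0m_\dd$, where $m_\dd\mid v$. The intersection is then a progression whose step $s\asymp\Nm\dd/m_\dd$ is independent of $r$.

On this line $|z|^2=u^2+O(R^2)$, where $u$ is arc length measured from the point nearest to the origin. By \eqref{eq:range}, the sum of the smooth weight over the progression is
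\[
\frac1s\int_\R f\Big(\frac{u^2}X\Big)\log^j\frac{u^2}{\Nm\dd}\rd u+O\Big(\LL^{O(1)}\Big(1+\frac{X^{1/2-\eta}}s\Big)\Big).
\]
There are $O(R/m_\dd)$ relevant values $r\neq0$, so the error terms contribute $O(RX^{1/2-\eta/2})$ in total. The integral is independent of $r$. Therefore the main term for one coset is
\[
\ll X^{1/2}\LL\frac{m_\dd}{\Nm\dd}\bigg|\sum_{r\equiv v\bmod q_0m_\dd}\gamma_r\bigg|.
\]
Put $Q=\LL^{A+2}$. By uniformity, the ideals with $m_\dd\le Q$ contribute $\ll RX^{1/2}Q\LL^{2-B}$. For the other ideals we bound the sum over $r$ by $O(R/m_\dd)$. Since $m_\dd$ divides $\dd$, they contribute
\[
\ll RX^{1/2}\LL^2\sum_{m>Q}m^{-2}\ll RX^{1/2}\LL^{-A}.\qed
\]

\section{Proof of Proposition \ref{prop:II}}\label{sec:typeII}

\subsection{A mean square over lines modulo $\Delta$}
The next lemma is a variant of \cite[Corollary 2]{HBL} without coprimality conditions.

\begin{lemma}\label{lem:lines}
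Let $\gamma_1,\gamma_2$ be $1$-bounded functions supported on $0<|r|\le R$, and let $1\le H,Q\le X$. Suppose that the sum of $\gamma_2$ over any residue class with modulus at most $Q^2$ is $O(\kappa R)$. Then
\[
\sum_{1\le\Delta\le H}\ \sum_{\vartheta\bmod\Delta}\bigg|\sum_{r_2\equiv\vartheta r_1\bmod\Delta}\gamma_1(r_1)\gamma_2(r_2)\bigg|^2\ll\LL^4\Big(HR^2+\frac{R^4}Q+\kappa^2Q^3R^4\Big).
\]
\end{lemma}

\begin{proof}
After expanding the square, we must count the $\vartheta\bmod\Delta$ with $r_2\equiv\vartheta r_1$ and $r_2'\equiv\vartheta r_1'$. Put $g=(r_1,r_1',\Delta)$. There are $g$ solutions if
\[
g\mid(r_2,r_2')\quad\text{and}\quad (r_1r_2'-r_1'r_2)/g^2\equiv0\pmod{\Delta/g},
\]
and none otherwise. We detect the condition $(r_1/g,r_1'/g,\Delta/g)=1$ by M\"obius inversion, and the congruence by additive characters. The sum over $\vartheta$ is then at most
\[
\sum_{ghd=\Delta}\frac gd\sum_{v\bmod d}\Big|\Phi_{g,h}\Big(\frac vd\Big)\Big|^2,\qquad
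\Phi_{g,h}(x)=\sum_{m,n}\gamma_1(ghm)\overline{\gamma_2(gn)}e(xmn).
\]
Summing over $\Delta$ and writing $v/d$ in lowest terms, we get the bound
\[
\ll\LL\sum_{g,h\geq1}g\sum_{q\le H/(gh)}\frac1q\sum_{\substack{v\bmod q\\(v,q)=1}}\Big|\Phi_{g,h}\Big(\frac vq\Big)\Big|^2.
\]
The polynomial $\Phi_{g,h}$ has degree at most $Y=R^2/(g^2h)$. The sum of the squared moduli of its coefficients is $O(Y\LL^3)$. By \eqref{eq:LS}, the terms $q>Q$ contribute
\[
\ll\LL^4\sum_{g,h}g\Big(\frac H{gh}+\frac YQ\Big)Y\ll\LL^4\Big(HR^2+\frac{R^4}Q\Big).
\]
For $q\le Q<g$ we use $\Phi_{g,h}\ll Y$, and these terms contribute $O(\LL R^4/Q)$. For $q,g\le Q$ we fix $m$ and split $n$ into classes modulo $q$. The hypothesis gives $\Phi_{g,h}(v/q)\ll\kappa qR^2/(gh)$, so these terms contribute $O(\LL^2\kappa^2Q^3R^4)$.
\end{proof}

\subsection{First Cauchy--Schwarz}
We first reduce to bounded coefficients and primitive $w$. Let $Q_1$ be a large power of $\LL$. The number of $x\in\OO$ with $|x|^2\ll X$ and $0<|\ell(x)|\le R$ that are divisible by a rational integer $g>Q_1$ is $O(RX^{1/2}/Q_1)$. By Lemma \ref{lem:div} and Cauchy--Schwarz, we may therefore discard the terms in which such a $g$ divides $w$. By the same lemma we may discard those with $\tau(z)>Q_1$ or $\tau(w)>Q_1$. In the remaining terms write $w=gw'$ with $w'$ primitive, fix $g\le Q_1$, and absorb $g$ into $z$.

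Since $A$ is arbitrary, we may now assume that $|\alpha_z|,|\beta_w|\le1$, that $\beta$ is supported on primitive elements, and that $X^{1/3}\LL^{-O(1)}\le N\le M$. By \eqref{eq:range}, the quantity $H=R(N/M)^{1/2}$ satisfies
\[
X^\eta\le H\le R.
\]
There is an injective linear map $z\mapsto u$ from $\OO$ to itself such that $\ell(zw)=\det(w,u)$ for all $w$. In particular $|u|\asymp|z|$. Choose a suitable fixed smooth $f_0\ge0$ with compact support in $(0,\infty)$. By Cauchy--Schwarz it suffices to show, for every $A$, that
\begin{equation}\label{eq:U}
\mathcal U:=\sum_{u\in\OO}f_0\Big(\frac{|u|^2}M\Big)\bigg|\sum_{|w|^2\sim N}\beta_w\gamma_{\det(w,u)}\bigg|^2\ll NR^2\LL^{-A}.
\end{equation}
Expand the square and put $\Delta=\det(w_1,w_2)$ and $L=\LL^A$.

\textbf{Small determinants.} For fixed $w_1$ there are $\ll R(M/N)^{1/2}=R^2/H$ elements $u$ with $|u|^2\ll M$ and $|\det(w_1,u)|\le R$. For fixed $w_1$ and $\Delta$ there are $O(1)$ elements $w_2$. So the terms with $|\Delta|\le H/L$, including $\Delta=0$, contribute $O(NR^2/L)$.

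\textbf{The remaining terms.} Let $|\Delta|>H/L$ and $w_2\equiv\vartheta w_1\pmod\Delta$. The substitution $r_j=\det(w_j,u)$ has the inverse $u=(r_1w_2-r_2w_1)/\Delta$. It maps $\OO$ bijectively onto the set of pairs with $r_2\equiv\vartheta r_1\pmod\Delta$. Thus the sum over $u$ equals
\[
\sum_{r_2\equiv\vartheta r_1\bmod\Delta}\gamma_{r_1}\overline{\gamma_{r_2}}\,f_0\bigg(\frac{|r_1w_2-r_2w_1|^2}{\Delta^2M}\bigg).
\]
This vanishes unless $|\Delta|\ll H$. As a function of $(r_1/R,r_2/R)\in[-2,2]^2$, the smooth weight has $j$th derivatives $O_j(L^j)$. We multiply it by a fixed cutoff and apply Fourier inversion. The sum is then
\[
\ll L^6\int_{\R^2}\frac{|S_t(\Delta,\vartheta)|}{(1+|t|)^6}\rd t,\qquad
S_t(\Delta,\vartheta)=\sum_{r_2\equiv\vartheta r_1\bmod\Delta}\gamma_{r_1}\overline{\gamma_{r_2}}\,e\Big(\frac{t_1r_1+t_2r_2}R\Big).
\]

\subsection{Second Cauchy--Schwarz}
The last bound depends on $w_1,w_2$ only through $\Delta$ and $\vartheta$. By Lemma \ref{lem:pairs},
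\[
\sum_{\substack{w_1,w_2\\ 0<|\Delta|\ll H}}|S_t(\Delta,\vartheta)|\ll\sum_{1\le\Delta\ll H}\frac N\Delta\sum_{\vartheta}|S_t(\Delta,\vartheta)|\ll N\LL^{1/2}\bigg(\sum_{1\le\Delta\ll H}\sum_\vartheta|S_t(\Delta,\vartheta)|^2\bigg)^{1/2}.
\]
By uniformity and partial summation, Lemma \ref{lem:lines} applies with $Q=\LL^{B/2}$ and $\kappa=(1+|t|)\LL^{-B}$. Since $H\le R$, we obtain
\[
\mathcal U\ll NR^2\big(L^{-1}+L^6\LL^3(R^{-1/2}+\LL^{-B/4})\big).
\]
This proves \eqref{eq:U} when $B$ is large. \qed

\section{Large values of smooth Hecke sums}\label{sec:large}

In this section $\tau$ denotes a point of $\HH$, and $\mathrm d\nu=y^{-2}\rd x\rd y$ is the hyperbolic measure. The constants in the exponents $O(\eps)$ are absolute.

\begin{lemma}\label{lem:sixth}
Let $\eps>0$, $1\le N\le K\le X$ and $3\le q\le X^\eps$. Let $\chi$ be a $1$-bounded function on $\OO/q$. Let $\psi$ be supported in $[1/2,2]$, with $\psi^{(j)}\ll_jX^{j\eps}$, and put
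\[
Z(k)=\sum_{z\in\OO}\chi(z)\xi_k(z)\psi(|z|^2/N).
\]
Then, for $V\geq1$, the number $J$ of integers $|k|\sim K$ with $|Z(k)|\ge VN^{1/2}$ satisfies
\[
J\ll X^{O(\eps)}K^2V^{-6}.
\]
\end{lemma}

By conjugation it suffices to count positive $k$. We shall show that
\begin{equation}\label{eq:short}
JV^2N\ll X^{O(\eps)}\big(JGN+NK(J/G)^{1/2}\big)
\end{equation}
for every $G\ge X^\eps$. To deduce the lemma, take $G=V^2X^{-C\eps}$ with a large absolute constant $C$, so that the first term on the right may be omitted. If this $G$ is less than $X^\eps$, then the trivial bound $J\ll K$ is enough.

\subsection{Short second moments}
Choose a maximal $G$-separated subset $\mathcal K$ of the $J$ integers. Let $W\ge0$ be a fixed Schwartz function with $W\ge1$ on $[-1,1]$, such that $\check W(y)=\int W(x)e^{ixy}\rd x$ is supported in $[-1,1]$. By Poisson summation in $k$,
\begin{align*}
JV^2N&\le\sum_{k_1\in\mathcal K}\sum_{k\in\Z}W\Big(\frac{k-k_1}G\Big)|Z(k)|^2\\
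&=G\sum_{z,z'}\overline{\chi(z)\psi(|z|^2/N)}\,\chi(z')\psi(|z'|^2/N)\,\check W(G\omega)\sum_{k\in\mathcal K}e^{ik\omega},
\end{align*}
where $\omega=\arg(z'/z)\in(-\pi,\pi]$.

Suppose that $z=gz_0$ with $z_0$ primitive. Then there are $O(g)$ elements $z'$ with a given value of $\det(z,z')$. Hence each value of the determinant is taken by $O(N\LL)$ pairs. The pairs with $|\det(z,z')|\le X^{2\eps}$ therefore give the first term in \eqref{eq:short}.

Among the other pairs we may assume that $\omega>0$, by symmetry. Let $n=|\det(z,z')|$, and restrict to a dyadic range $n\sim D$. Since $n\asymp N\omega$, we have
\[
X^{2\eps}\le D\ll N/G.
\]
We put
\[
y_0=D/N\ll1/G,\qquad T=Ky_0\ge D.
\]

\subsection{Passing to sublattices}
The pair $(z,z')$ is a positively oriented basis of a sublattice $\mathfrak M\subseteq\OO$ of index $n$. For each such $\mathfrak M$ fix a basis $e_1,e_2$ such that $\tau_{\mathfrak M}=e_2/e_1$ lies in the standard fundamental domain of $\SL_2(\Z)$. The positively oriented bases of $\mathfrak M$ correspond bijectively to the matrices $g\in\SL_2(\Z)$, in such a way that $z'/z=g\tau_{\mathfrak M}$.

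At the cost of a factor $q^3$ we fix the class $g_0$ of $g$ modulo $q$. Then $\overline{\chi(z)}\chi(z')$ depends only on $\mathfrak M$. If $\Omega$ is the covolume of $\OO$ and $\tau=z'/z$, then
\begin{equation}\label{eq:cov}
|z|^2=\frac{n\Omega}{\Im\tau},\qquad|z'|^2=|\tau|^2|z|^2.
\end{equation}
So the product of the three smooth weights is a smooth function of $n/D$, $\Re\tau$ and $\Im\tau/y_0$. Its $j$th derivatives are $O_j(X^{j\eps})$, and it is supported in the region
\begin{equation}\label{eq:region}
0<\Re\tau\asymp1,\qquad\Im\tau\asymp y_0,\qquad\arg\tau\le1/G.
\end{equation}
We remove the dependence on $n/D$ by Fourier inversion, which costs a factor $X^{O(\eps)}$.

Call $\phi$ a \emph{wave} if it has the form
\[
\phi(\tau)=h(\tau)\sum_{k\in\mathcal K}c_ke^{ik\arg\tau},
\]
where $c_k\ll1$, and $h$ is supported in \eqref{eq:region} with $j$th derivatives $O_j(X^{j\eps})$ in $\Re\tau$ and $\Im\tau/y_0$. Put
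\[
P_\phi(\tau)=\sum_{\substack{g\in\SL_2(\Z)\\ g\equiv g_0\bmod q}}\phi(g\tau).
\]
Since $GD\ll N$, the bound \eqref{eq:short} follows once we show that every wave satisfies
\begin{equation}\label{eq:goal}
\sum_{[\OO:\mathfrak M]\sim D}|P_\phi(\tau_{\mathfrak M})|\ll\LL DK(J/G)^{1/2}.
\end{equation}

\subsection{The norm of the Poincar\'e series}
We claim that for every wave
\begin{equation}\label{eq:norm}
\int_{\Gamma(q)\backslash\HH}|P_\phi|^2\rd\nu\ll\frac J{Gy_0^2}.
\end{equation}
By unfolding, the left-hand side is at most
\[
\sum_{g\in\SL_2(\Z)}\bigg|\int_\HH\phi(\tau)\overline{\phi(g\tau)}\rd\nu\bigg|.
\]
Let $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, and suppose that both $\tau$ and $g\tau$ satisfy \eqref{eq:region}. Then $|c\tau+d|\asymp1$ and $|a\tau+b|\asymp1$. It follows that $c\ll1/y_0$, and that all entries of $g$ are $O(1+|c|)$. Let $C_0$ be a large constant.

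\textbf{The terms with $|c|\le C_0$.} There are $O(1)$ of these. By Cauchy--Schwarz and polar coordinates, each is at most
\[
\int_\HH|\phi|^2\rd\nu\ll y_0^{-2}\int_0^{1/G}\bigg|\sum_{k\in\mathcal K}c_ke^{ik\omega}\bigg|^2\rd\omega\ll\frac J{Gy_0^2},
\]
because $\mathcal K$ is $G$-separated.

\textbf{The terms with $|c|>C_0$.} Write $\tau=x+iy$, and use the coordinates $s=cx+d$ and $t=y/y_0$. Put $\sigma=cy_0\ll1$ and $m=s^2+\sigma^2t^2$. On the support we have $t\asymp1$ and $m\asymp1$, and
\[
x=\frac{s-d}c,\qquad\Re g\tau=\frac ac-\frac s{cm},\qquad\Im g\tau=\frac{y_0t}m.
\]
In particular, all derivatives of $x$ and $\Re g\tau$ with respect to $s,t$ are $O(1/|c|)$. The amplitude $h(\tau)\overline{h(g\tau)}$ has $j$th derivatives $O_j(X^{j\eps})$ in these coordinates.

For $k,k'\in\mathcal K$ write the phase $k\arg\tau-k'\arg g\tau$ as $T\Psi(s,t)$. Then
\[
\Psi(s,t)=\lambda t-\lambda'\frac tm+O(y_0^2),\qquad\lambda=\frac k{Kx},\quad\lambda'=\frac{k'}{K\Re g\tau},
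\]
and the same error bound holds after differentiation. Both $\lambda$ and $\lambda'$ are positive and $\asymp1$. Thus all derivatives of $\Psi$ are bounded, and
\[
\nabla\Psi=\bigg(\frac{2\lambda'st}{m^2},\ \lambda+\lambda'\frac{\sigma^2t^2-s^2}{m^2}\bigg)+O\Big(\frac1{|c|}+y_0^2\Big).
\]
If $s^2\ge m/2$, then the first component of the main term is $\gg1$ in absolute value. Otherwise the second component is at least $\lambda$. Hence $|\nabla\Psi|\gg1$ when $C_0$ is large. Since $T\ge X^{2\eps}$, repeated integration by parts shows that each integral is $O(X^{-100})$. This is negligible after summing over $g,k,k'$, and \eqref{eq:norm} follows.

\subsection{Spacing of the points $\tau_{\mathfrak M}$}
Let $\mathcal T$ be the set of distinct points $\tau_{\mathfrak M}$ in \eqref{eq:goal}, and let $\mathfrak m(\tau)$ be their multiplicities.

Write $(e_1,e_2)=\zeta\cdot(e_1^*,e_2^*)$, where $\zeta\in\OO$ and $e_1^*,e_2^*$ are coprime in $\OO$. The pair $(e_1^*,e_2^*)$ is determined by $\tau_{\mathfrak M}$ up to a unit. If it spans a sublattice of index $n_0$, then $|\zeta|^2n_0\sim D$, and so $\mathfrak m(\tau_{\mathfrak M})\ll D/n_0$. There are $\sigma_1(n_0)=\sum_{d\mid n_0}d$ sublattices of index $n_0$. Therefore
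\begin{equation}\label{eq:mult}
\sum_{\tau\in\mathcal T}\mathfrak m(\tau)^2\ll D^2\sum_{n_0\le2D}\frac{\sigma_1(n_0)}{n_0^2}\ll D^2\LL.
\end{equation}

Let $\tau=e_2/e_1$ and $\tau'=e_2'/e_1'$ be distinct points of $\mathcal T$. Then $e_2e_1'-e_1e_2'$ is a non-zero element of $\OO$. By \eqref{eq:cov},
\[
|\tau-\tau'|\ge\frac1{|e_1e_1'|}\asymp\frac{(\Im\tau\Im\tau')^{1/2}}D.
\]
So the hyperbolic distance between them is $\gg1/D\ge1/T$. We also have $\Im\tau\ll D\le T$. For a small constant $c_1>0$, the hyperbolic discs $\mathcal D_\tau$ of radius $c_1/T$ about the points of $\mathcal T$ are therefore disjoint. They lie in $\{|x|\le1,\ y\ge1/2\}$, which is covered by $O(1)$ fundamental domains.

Let $\Delta_\HH=y^2(\partial_x^2+\partial_y^2)$. The Sobolev inequality and the interior elliptic estimate, rescaled to $\mathcal D_\tau$, give
\[
|P_\phi(\tau)|^2\ll T^2\int_{\mathcal D_\tau}\big(|P_\phi|^2+|T^{-2}\Delta_\HH P_\phi|^2\big)\rd\nu.
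\]
The operator $\Delta_\HH$ commutes with the group action, and $T^{-2}\Delta_\HH\phi$ is a sum of three waves, with coefficients $c_k(k/K)^j$ for $j=0,1,2$. Hence \eqref{eq:norm} yields
\[
\sum_{\tau\in\mathcal T}|P_\phi(\tau)|^2\ll\frac{T^2J}{Gy_0^2}=\frac{K^2J}G.
\]
Together with \eqref{eq:mult} and Cauchy--Schwarz this proves \eqref{eq:goal}, and with it Lemma \ref{lem:sixth}. \qed

\section{Proof of Proposition \ref{prop:major}}\label{sec:major}

Throughout this section $K=X^{1/3-\eta}$.

\subsection{Hecke characters over primes}
\begin{lemma}\label{lem:primes}
Let $A>0$, let $\chi$ be a character of $(\OO/q)^\times$ with $3\le q\le\LL^A$, and let $f$ be a test function. Then
\[
\sum_{0<|k|\le K}\bigg|\sum_z\Lambda(z)\chi(z)\xi_k(z)f\bigg(\frac{|z|^2}X\bigg)\bigg|\ll X\LL^{-A}.
\]
\end{lemma}

\begin{proof}
We follow the scheme of \cite{HB82}. Let $\eps$ be small in terms of $\eta$. On ideals of norm at most $X$ we have Heath-Brown's identity
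\[
\Lambda=\sum_{j=1}^{10}(-1)^{j-1}\binom{10}j\mu_0^{*j}*1^{*(j-1)}*\log\Nm,
\]
where $\mu_0$ is the restriction of $\mu$ to norms at most $X^{1/10}$. We split each variable by a smooth dyadic partition of unity, and separate the variables in $f$ by Mellin inversion, truncated at $|t|\le X^\eps$. It then suffices to show, for every $A$, that
\begin{equation}\label{eq:prod}
\sum_{0<|k|\le K}\prod_j|Z_j(k)|\ll X\LL^{-A},\qquad Z_j(k)=\sum_{|z|^2\asymp N_j}c_j(z)\chi(z)\xi_k(z)|z|^{2it}.
\end{equation}
Here there are at most $20$ factors, $\prod_jN_j\asymp X$, and $c_j\ll1$. Each factor with $N_j>X^{1/5}$ has the form considered in Lemma \ref{lem:hecke}(iii) and Lemma \ref{lem:sixth}.

Call a factor \emph{long} if $N_j\ge X^{\eta/40}$. For each $k$, let $u(k)$ be the largest $u\le1/2$ such that $|Z_j(k)|\le N_j^{1-u}$ for all long factors. By Lemma \ref{lem:hecke}(ii) we have $u(k)\gg\LL^{-3/4}$. Bounding the other factors trivially, we get
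\[
\prod_j|Z_j(k)|\ll X^{1-(1-\eta/2)u(k)}.
\]
The $k$ with $u(k)=1/2$ contribute an acceptable amount, since there are at most $2K$ of them. We sort the others by the value of $u(k)$, in intervals of length $1/\LL$. Then \eqref{eq:prod} follows if every long factor $Z$, of length $N=X^\theta$, satisfies
\begin{equation}\label{eq:count}
J:=\#\{0<|k|\le K:\ |Z(k)|\ge N^{1-u}\}\ll X^{(1-\eta)u}\LL^{O(1)}\qquad(0\le u\le1/2).
\end{equation}
There are three cases.

\textbf{1. Some multiple $n\theta$ lies in $[1/3-\eta,(1-\eta)/2]$.} Here $n\ll1/\eta$ and $N^n\geq K$. Applying \eqref{eq:MVT} to $Z^n$ gives $J\ll N^{2nu}\LL^{O(1)}$, which is enough. The interval has length $1/6+\eta/2$, so this case includes all $\theta\le1/6+\eta/2$. With $n=2$ and $n=1$ it includes all remaining $\theta\le(1-\eta)/4$, and all $1/3-\eta\le\theta\le(1-\eta)/2$.

\textbf{2. We have $\theta>(1-\eta)/2$.} If $J\ne0$, then $N^{1-u}\ll KX^{O(\eps)}$ by Lemma \ref{lem:hecke}(iii). This forces $u\ge1/3$, and the trivial bound $J\le2K$ suffices.

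\textbf{3. We have $(1-\eta)/4<\theta<1/3-\eta$.} By \eqref{eq:MVT}, the integers $|k|\le N$ contribute $\ll N^{2u}\LL^{O(1)}$ to $J$. For $N<|k|\le K$ we use both \eqref{eq:MVT} and Lemma \ref{lem:sixth}, the latter on dyadic ranges, with $V=N^{1/2-u}$. These integers contribute
\[
\ll X^{O(\eps)}\min\{KV^{-2},K^2V^{-6}\}\le X^{O(\eps)}K^{3/2}V^{-4}.
\]
Since $V^4\ge X^{(1-\eta)(1/2-u)}$, this is at most $X^{(1-\eta)u-\eta+O(\eps)}$. This proves \eqref{eq:count}.
\end{proof}

\subsection{From sectors to strips}
Let $\mathcal J$ be an arc of length $O(RX^{-1/2})$. Selberg's polynomials of degree $K$ majorize and minorize its indicator function. Their mean values are $|\mathcal J|/(2\pi)+O(1/K)$, and their other coefficients are $O(|\mathcal J|+1/K)$. By \eqref{eq:range} we have $X/K\le RX^{1/2-\eta}$. Hence Lemmas \ref{lem:hecke}(i) and \ref{lem:primes} give
\begin{equation}\label{eq:sector}
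\sum_{\substack{z\equiv z_0\bmod q\\ \arg z\in\mathcal J}}\Lambda(z)f\bigg(\frac{|z|^2}X\bigg)=\frac{|\mathcal J|}{2\pi}\frac{|\OO^\times|X}{|(\OO/q)^\times|}\int_0^\infty f(u)\rd u+O(RX^{1/2}\LL^{-A})
\end{equation}
for every $A$, every test function $f$, all $3\le q\le\LL^{O(1)}$ and all $z_0\in(\OO/q)^\times$.

In Proposition \ref{prop:major} we may assume that $3q_0\mid q$, by splitting the progression. Let $L=\LL^{A+1}$. Write $f$ as a sum of $O(L)$ test functions $f_j$, where $f_j(|z|^2/X)$ is supported on $|z|=\varrho_j(1+O(1/L))$. On the $j$th piece we replace the condition
\[
\ell(z)=2|\delta||z|\cos(\arg\delta z)\in I\setminus\{0\}
\]
by $2|\delta|\varrho_j\cos(\arg\delta z)\in I$. This affects only those $z$ for which $\ell(z)$ is zero or is within $O(R/L)$ of an endpoint of $I$. The total error is $O(RX^{1/2}\LL/L)$.

The new condition restricts $\arg z$ to two arcs, of total length $(1+O(X^{-\eta}))|I|/(|\delta|\varrho_j)$. There are $\Sg_q(v)|\GG_q|/q$ classes $z_0\in\GG_q$ with $\ell(z_0)\equiv v\bmod q$. Moreover,
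\[
\sum_j\frac X{2\varrho_j}\int_0^\infty f_j(u)\rd u=\Big(1+O\Big(\frac1L\Big)\Big)X^{1/2}\int_0^\infty f(u^2)\rd u.
\]
We apply \eqref{eq:sector}, with a larger value of $A$, and sum over $j$ and $z_0$. This gives
\[
\sum_{\substack{r\in I\setminus\{0\}\\ r\equiv v\bmod q}}a(r)=\mathfrak c\,\frac{|I|}q\Sg_q(v)X^{1/2}\int_0^\infty f(u^2)\rd u+O(RX^{1/2}\LL^{-A}).
\]
By \eqref{eq:singmean}, the same formula holds for the sum of $b(r)$. \qed

\section{Proofs of Theorems \ref{thm:LT} and \ref{thm:HL}}

Both theorems follow from the next proposition.

\begin{proposition}\label{prop:main}
Let $\eps,A>0$ and $X^{1/6+\eps}\le R\le X^{1/2-\eps}$. Then
\[
\sum_{0<|r|\le R}\bigg|\sum_{\substack{z\in\GG,\ |z|^2\le X\\ \ell(z)=r}}\Lambda(z)-\mathfrak c\,\Sg(r)X^{1/2}\bigg|\ll RX^{1/2}\LL^{-A}.
\]
\end{proposition}

\begin{proof}
We first assume \eqref{eq:range} and work with a test function $f$. For $0<|r|\le R$ put
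\[
\gamma_r=\frac{a(r)-b(r)}{X^{1/2}\LL^2}.
\]
This is real and $1$-bounded for large $X$. By Proposition \ref{prop:major} it is $\LL^B$-uniform, for any fixed $B$. Hence $\sum_r\gamma_rb(r)\ll RX^{1/2}\LL^{-A}$ by Lemma \ref{lem:sing}.

Next consider
\[
\sum_r\gamma_ra(r)=\sum_{z\in\GG}\Lambda(z)\gamma_{\ell(z)}f(|z|^2/X).
\]
Let $U=X^{1/3}$. On ideals of norm greater than $U$, Vaughan's identity reads
\[
\Lambda=\mu_{\le U}*\log\Nm-(\mu_{\le U}*\Lambda_{\le U})*1+\Lambda_{>U}*(\mu_{>U}*1),
\]
where the subscripts restrict the norm. Note that $|\mu_{\le U}*\Lambda_{\le U}|\le\LL$. Proposition \ref{prop:I} handles the first term, and the part of the second term in which the bracketed factor has norm at most $U$. In everything else, both factors have norm $\gg X^{1/3}$. There we split dyadically, detect the condition $zw\in\GG$ by characters modulo $q_0$, and separate the variables in $f$ by Mellin inversion. Proposition \ref{prop:II} then applies. Thus $\sum_r\gamma_ra(r)\ll RX^{1/2}\LL^{-A}$ as well.

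Subtracting the two bounds gives $\sum_r(a(r)-b(r))^2\ll RX\LL^{2-A}$. Since $A$ is arbitrary, Cauchy--Schwarz shows that
\begin{equation}\label{eq:L1}
\sum_{0<|r|\le R}|a(r)-b(r)|\ll RX^{1/2}\LL^{-A}.
\end{equation}

Finally, approximate the condition $|z|^2\le X$ by a sum of $O(\LL)$ test functions at scales between $X\LL^{-2A-2}$ and $X$, smoothing the top endpoint over a length $X\LL^{-A-1}$. This changes both the count and the main term on each line by $O(X^{1/2}\LL^{-A})$. If $\eta\le\eps/2$, then \eqref{eq:range} holds at each of these scales. The proposition now follows from \eqref{eq:L1}.
\end{proof}

The elements $z$ with $|z|^2\le X$ whose norm is not a rational prime have total weight $\sum\Lambda(z)\ll X^{1/2}\LL$. So Proposition \ref{prop:main} remains true when $z$ is restricted to have prime norm.

\begin{proof}[Proof of Theorem \ref{thm:LT}]
The CM field $F$ of $E$ has class number one. After an isogeny over $\Q$ we may assume that $E$ has complex multiplication by $\OO$. Deuring's theorem \cite[Chapter II, Sections 9--10]{Si} provides a modulus $q_0$ and a character $\epsilon:(\OO/q_0)^\times\to\OO^\times$ with the following properties. The product $\epsilon(z)z$ depends only on the ideal $(z)$. For $p\nmid q_0$ we have $a_p(E)=\Tr(\epsilon(z)z)$ if $p=|z|^2$, and $a_p(E)=0$ if $p$ is inert. We may take $q_0$ to be divisible by $6$, by the conductor of $E$ and by the discriminant of $F$.

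Let $\GG=\ker\epsilon$. Every ideal coprime to $q_0$ has exactly one generator in $\GG$, so that $|\OO^\times||\GG|=|(\OO/q_0)^\times|$. For $r\neq0$, each prime $p\nmid q_0$ with $a_p(E)=r$ corresponds to exactly two elements $z\in\GG$ of norm $p$ and trace $r$, and conversely. The group $\GG_q$ is the Galois group of $F(E[q])/F$, and the Lang--Trotter constant is (see \cite{Jo,WX})
\begin{equation}\label{eq:CEr}
C_{E,r}=\frac1{2\pi}\lim_{q=n!\to\infty}\frac{q\,\#\{z\in\GG_q:\ \Tr z\equiv r\bmod q\}}{|\GG_q|}.
\end{equation}
Write $\Tr\OO=e_0\Z$, where $e_0\in\{1,2\}$, and take $\ell=\Tr/e_0$. Then $\mathfrak c=e_0/\pi$ and $\mathfrak c\,\Sg(r)=2C_{E,e_0r}$. If $e_0\nmid r$, then $C_{E,r}=0$ and no $p\nmid q_0$ has $a_p(E)=r$. The theorem now follows from Proposition \ref{prop:main}, with $2A$ in place of $A$, and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HL}]
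Take $\OO=\Z[i]$, $\ell=\Im$, $q_0=4$ and $\GG=(\OO/4)^\times$. Then $\mathfrak c=8/\pi$ and $\Sg_4=1$. Let $\chi_4$ be the non-trivial character modulo $4$. Comparing Euler factors in the proof of Lemma \ref{lem:sing} gives
\[
C_b=\Sg(b)\prod_p\Big(1-\frac{\chi_4(p)}p\Big)=\frac4\pi\Sg(b).
\]
Each prime $n^2+b^2$ with $n\ge1$ corresponds to the two elements $\pm n+ib$. Higher prime powers contribute $O(X^{1/2}\LL^2)$ in total. We conclude as before.
\end{proof}

\end{document}
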